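# Graphs with nonnegative Bakry–Émery curvature: integer dimension, flat scaling limits, and splitting

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a structure theorem for bounded-degree graphs satisfying $CD(0,\infty)$. Up to constants depending only on the degree, all balls have the volumes of balls in a single product of cycles and lines. In particular, the growth exponent exists and is an integer. Every scaling limit is a noncollapsed $RCD(0,k)$ space that is flat outside a closed null set. We also prove a Cheeger–Gromoll splitting theorem. No symmetry is assumed.

## 1. Introduction

Let $G$ be a connected, locally finite graph with rates $q(x,y)>0$ on its oriented edges and a measure $m$ satisfying $m(x)q(x,y)=m(y)q(y,x)$. Set
$$\Delta f(x)=\sum_y q(x,y)(f(y)-f(x)),\qquad 2\Gamma(f,g)=\Delta(fg)-f\Delta g-g\Delta f,$$
$$2\Gamma_2(f,g)=\Delta\Gamma(f,g)-\Gamma(f,\Delta g)-\Gamma(g,\Delta f).$$
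The condition $CD(0,N)$ means $\Gamma_2(f)\ge(\Delta f)^2/N$ for all $f$. We write $d$ for the graph distance, $B(x,r)$ for its closed balls, $V(x,r)=m(B(x,r))$, and $\operatorname{av}_B$ for the $m$-average over $B$.

### Previous results

- Münch [M] proved that $CD(0,N)$ implies volume doubling on finite graphs. Pajot and Russ [PR] extended this to infinite graphs of bounded geometry.
- Blachar, Pajot and Salez [BPS] proved doubling under $CD(0,\infty)$ for edge-regular graphs.
- Guo, Huang and Huang [GHH] proved doubling and the Poincaré inequality under $CD(0,\infty)$ for all unweighted graphs of bounded degree. This settled the polynomial growth conjecture of Cushing, Liu and Peyerimhoff.
- Ding, Liu and Zhou [DLZ] extended both properties to uniformly elliptic chains with $m$ bounded above and below. They also proved a Li–Yau inequality and the sharp bound $V(x,r)\lesssim r^{\lfloor D/2\rfloor}$, where $D$ is the maximal degree.

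These inequalities leave open what such graphs look like. To my knowledge, it was not known whether a growth exponent exists, or whether scaling limits satisfy a Lott–Sturm–Villani curvature bound. The lack of a discrete splitting theorem is pointed out in [HM]. For Ollivier curvature, a structure theorem is known for transitive graphs [BHM, BB].

### New results

Fix $D$, a finite set $Q\subset(0,\infty)$, and $C_0$. Let $\mathcal G$ be the class of $CD(0,\infty)$ graphs with degrees at most $D$ and rates in $Q$ such that, for all $x$, $f$ and $r\ge1$,
$$V(x,2r)\le C_0V(x,r),\qquad \operatorname{av}_{B(x,r)}|f-\operatorname{av}_{B(x,r)}f|^2\le C_0r^2\operatorname{av}_{B(x,C_0r)}\Gamma(f).\tag{1}$$
Condition (1) is automatic in each of the following cases.

- **Unweighted $CD(0,\infty)$ graphs of degree at most $D$**, with the combinatorial or the normalized Laplacian [GHH, DLZ]. Here $Q$ and $C_0$ depend only on $D$.
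- The $CD(0,N)$ chains of [PR] whose transition probabilities take finitely many values. Doubling is [PR], and the appendix gives the Poincaré inequality.

Unless stated otherwise, constants, including those in $\asymp$, depend only on $\mathcal G$. Put $K=\lfloor D/2\rfloor$.

**Theorem A (integer dimension).** *For each $G\in\mathcal G$ there are $\infty\ge\ell_1\ge\dots\ge\ell_K\ge1$ such that*
$$V(x,r)\asymp m(o)\prod_{i=1}^K\min(r,\ell_i)\qquad\text{for all }x,o\in G,\ r\ge1.$$

Let $k$ be the number of infinite $\ell_i$. Then $V(x,r)\asymp r^k$ uniformly in $x$, with constants depending on $G$. By [D2], the heat kernel satisfies $p_t(x,x)\asymp t^{-k/2}$ for $t\ge 1$, and the walk is recurrent exactly when $k\le2$.

For scaling limits we use the intrinsic distance
$$\rho(x,y)=\sup\{f(x)-f(y):\Gamma(f)\le1\}\asymp d(x,y).$$
A *blow-down sequence* $(G_n,x_n,R_n)$ consists of $G_n\in\mathcal G$, $x_n\in G_n$ and $R_n\to\infty$. Its *limit* is the pointed measured Gromov–Hausdorff limit of $(G_n,\rho/R_n,m/V(x_n,R_n),x_n)$. By doubling, the limit exists along a subsequence. If $(G_n,x_n)=(G,o)$ for all $n$, it is called a *tangent cone at infinity* of $G$.

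**Theorem B (scaling limits).** *Every limit $(X,\rho,\mu)$ is a point or an $RCD(0,k)$ space with $\mu=c\mathcal H^k$, for an integer $k\le K$. Its regular set is open, convex, of full measure, and locally isometric to $\mathbb R^k$. The rescaled heat kernels converge to that of $X$.*

**Theorem C (splitting).** *Let $G\in\mathcal G$. Let $F=(f_1,\dots,f_j)$ be a basis of the Lipschitz harmonic functions modulo constants.*

1. *A function $f$ is Lipschitz and harmonic if and only if $\Gamma_2(f)\equiv0$. Moreover $j\le K$.*
2. *The increments of $F$ generate a lattice $\Lambda\subset\mathbb R^j$. The matrices $T_s(x,y)=q(x,y)\mathbf 1_{F(y)-F(x)=s}$, $s\ne0$, commute with each other and with $\Delta$. They have constant row sums $c_s=c_{-s}$. Thus $F$ maps the random walk on $G$ to a symmetric random walk on a translate of $\Lambda$.*
3. *The maximal Euclidean factor of every tangent cone at infinity is $\mathbb R^j$. In particular, $j\ge1$ if $G$ contains an asymptotic line, that is, if $\rho(o,y_n)\sim\rho(o,z_n)\sim\frac12\rho(y_n,z_n)\to\infty$ for some $y_n,z_n$.*
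4. *$G$ has at most two ends. If it has two, then $j=1$ and $G$ has linear growth.*

These graphs are therefore more rigid than manifolds with $\mathrm{Ric}\ge0$. A paraboloid has growth $r^{3/2}$, and Lipschitz harmonic functions on such manifolds need not be parallel [KW].

**Singular limits occur.** Glue three quadrants of $\mathbb Z^2$ around a triangular face to form a 4-regular plane graph. If $f(x)=0$, then $\Gamma_2(f)(x)$ is $\frac12(\sum_{y\sim x} f(y))^2-\sum_{y\sim x} f(y)^2$ plus one term for each face at $x$. A face containing the neighbours $y,y'$ contributes at least $\frac12(f(y)-f(y'))^2$, so the total is nonnegative. The scaling limit is a cone of angle $3\pi/2$.

**Finiteness of $Q$ is necessary.** On $\mathbb N$ take $q(x,x\pm1)=\frac12\pm\epsilon_x$ with $\epsilon_x=a/(2x+2a)$ and $a>0$. The Bochner formula of [PR, §3] reduces $CD(0,N)$, for $N>2$, to
$$q(x,x+1)/\epsilon_{x+1}-q(x,x-1)/\epsilon_{x-1}\ge 2N/(N-2),$$
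with the second term omitted at $x=0$. The left side equals $2+2/a$. So $CD(0,2a+2)$ holds, while $V(0,r)$ grows like $r^{2a+1}$.

**Method.** The outline follows Cheeger–Colding theory, with three new steps. Functions with $\Gamma_2=0$ generate commuting operators (§3). Almost parallel 1-forms can be rounded to exactly parallel ones (§4). At regular points these forms have primitives (§6). The resulting coordinates carry an exactly conserved volume density, which gives Theorem A.

## 2. Tools

Write $P_t=e^{t\Delta}$, let $p_t$ be its kernel with respect to $m$, and put $|\nabla u|(x)=\max_{y\sim x}|u(y)-u(x)|$. For Lipschitz $f$, the function $a(s)=P_s((P_{t-s}f)^2)$ satisfies
$$a'=2P_s\Gamma(P_{t-s}f),\qquad a''=4P_s\Gamma_2(P_{t-s}f)\ge0.\tag{2}$$
Hence
$$2t\,\Gamma(P_tf)\le P_t(f^2)-(P_tf)^2\le2t\,P_t\Gamma(f).\tag{3}$$

The following are standard consequences of (1), for $r,t\ge1$ [D1, D2, HK].

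**(H)** Nonnegative harmonic functions on $G$ are constant. If $u\ge0$ is subharmonic on $B(x,2r)$, then $\max_{B(x,r)}u\le C\operatorname{av}_{B(x,2r)}u$. If $u\ge0$ is superharmonic on $B(x,3r)$, then $\operatorname{av}_{B(x,r)}u^{\epsilon}\le C\min_{B(x,r)}u^\epsilon$, for a fixed $\epsilon>0$.

**(S)** For some $p>2$, $\big(\operatorname{av}_{B(x,r)}|u-\operatorname{av}_{B(x,r)}u|^p\big)^{2/p}\le Cr^2\operatorname{av}_{B(x,2r)}\Gamma(u)$.

**(K)** We have $p_t(x,y)\ge c_A/V(x,\sqrt t)$ when $d(x,y)\le A\sqrt t$, and
$$p_t(x,y)+\sqrt t\,|\nabla p_t(x,\cdot)|(y)\le \frac{C}{V(x,\sqrt t)}e^{-c\,d(x,y)/\sqrt t}.$$

The gradient bound follows from the upper bound, since (3) gives $2t\,\Gamma(p_{2t}(x,\cdot))\le\|p_t(x,\cdot)\|_\infty\, p_{2t}(x,\cdot)$.

We also use four results on $RCD$ spaces.

**(R1)** [AGS, EKS] Let $\mathcal E$ be a strongly local, conservative Dirichlet form on $L^2(X,\mu)$. Assume $BE(0,N)$, meaning that $a''\ge\frac4NP_s((\Delta P_{t-s}f)^2)$ weakly. Then (3) holds. Suppose also that the intrinsic distance $d_{\mathcal E}$ is complete and induces the topology, that balls grow polynomially, and that bounded functions with $\Gamma(f)\le1$ have continuous representatives. Then $(X,d_{\mathcal E},\mu)$ is $RCD(0,N)$, with heat flow $P_t$.

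**(R2)** An $RCD(0,N)$ space satisfies the Bishop–Gromov inequality and the Bochner inequality $\Gamma_2(f)\ge|\mathrm{Hess}f|^2\mu$ [G2]. It splits off $\mathbb R$ if it contains a line [G1]. It splits off $\mathbb R^j$ if it carries $j$ harmonic functions with orthonormal gradients [ABS, Lemma 1.21].

**(R3)** [BNS, Theorem 3.4] In an $RCD(0,N)$ space, let $F:B_{6s}(z)\to\mathbb R^k$ have harmonic components with orthonormal gradients. Then there are a metric space $Z$ and a map $h$ such that $(F,h):B_{s/k}(z)\to\mathbb R^k\times Z$ is an isometric embedding.

**(R4)** Call a point *$k$-regular* if all its tangent cones are $\mathbb R^k$. In an $RCD(0,N)$ space, almost every point is $k$-regular for some $k$ [MN]. Tangent cones taken along the same sequence of scales vary continuously along the interior of any geodesic [De].

## 3. Parallel functions and forms

Fix $\kappa>D\max Q$, so that the matrix $A=\Delta+\kappa$ is nonnegative with positive diagonal. Given $f$, put $df(x,y)=f(y)-f(x)$ and $T_s(x,y)=A(x,y)\mathbf 1_{df(x,y)=s}$.

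**Proposition 1.** *Let $G\in\mathcal G$ and $\Gamma_2(f)\equiv0$. Then all the $T_s$ commute, and $T_s1$ is a constant $c_s=c_{-s}$. In particular, $\Delta f=0$ and $\Gamma(f)$ is constant.*

*Proof.* Since $\Gamma_2\ge0$, Cauchy–Schwarz gives $\Gamma_2(f,g)=0$ for all $g$. View functions as multiplication operators and put $h=\Delta f$. Using $2\Gamma(f,\cdot)=[\Delta,f]-h$, the identity $\Gamma_2(f,\cdot)=0$ becomes
$$[\Delta,[\Delta,f]]+(\Delta h)=2[\Delta,h].$$
The left side is symmetric with respect to $m$ and the right side is antisymmetric, so both vanish. Thus $h$ is constant and $[\Delta,[\Delta,f]]=0$. Also $\Delta\Gamma(f)=2\Gamma_2(f)=0$, so $\Gamma(f)$ is constant by (H).

The matrices $A_i(x,y)=A(x,y)\,df(x,y)^i$ are therefore bounded on $\ell^2(m)$, and $[A_0,A_1]=0$. We prove $[A_i,A_j]=0$ by induction on $i+j$.

Assume this for $i+j\le n$, where $n\ge1$. The derivation $[\,\cdot\,,f]$ sends $A_i$ to $A_{i+1}$. Hence $[A_{i+1},A_j]=-[A_i,A_{j+1}]$ when $i+j=n$. So every commutator of total degree $n+1$ equals $\pm Z$, where
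$$Z=[A_0,A_{n+1}]=-[A_1,A_n].$$
The second expression commutes with $A_0=A$. Consequently $e^{itA}A_{n+1}e^{-itA}=A_{n+1}+itZ$. The left side is bounded in $t\in\mathbb R$, so $Z=0$.

Each entry of $[A_i,A_j]=\sum_{s,t}s^it^j[T_s,T_t]$ is a finite sum, so $[T_s,T_t]=0$ for all $s,t$. Then $\Delta T_s1=T_s\Delta1=0$, and $T_s1$ is a constant $c_s$ by (H).

By reversibility, $|c_s-c_{-s}|V(x,r)\le C(V(x,r+1)-V(x,r))$. Since the volume grows subexponentially, $c_s=c_{-s}$. ∎

**Lemma 2.** *There is $L\ge5$ with the following property. If $G\in\mathcal G$ and $\Gamma_2(f)=0$ on $B(x,L)$, then $(B(x,5),q,f)$ is isomorphic to $(B(x',5),q',f')$ for some $G'\in\mathcal G$ and some $f'$ with $\Gamma_2(f')\equiv0$.*

*Proof.* Rooted graphs in $\mathcal G$ form a compact space under local convergence, since there are finitely many balls of each radius and each defining inequality involves only a finite ball.

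Fix $(G',x')$, and let $U_l$ be the space of functions with $\Gamma_2=0$ on $B(x',l)$. It is linear because $\Gamma_2\ge0$. On each fixed ball, the restrictions of $U_l$ decrease with $l$ and so stabilize. An element of the stable space on one ball extends to an element of the stable space on the next ball. It therefore extends to a global solution.

So some $l$ works for $(G',x')$. The same $l$ works for every rooted graph with the same ball of radius $l+2$. Take a finite subcover. ∎

A *form* is an antisymmetric function $\alpha$ on oriented edges, with $\alpha(x,x)=0$. It is *harmonic at $x$* if $\sum_yq(x,y)\alpha(x,y)=0$. It is *closed at $x$* if it equals some $df$ on the edges inside $B(x,L+2)$. We put $\Gamma(\alpha,\beta)(x)=\frac12\sum_yq(x,y)\alpha(x,y)\beta(x,y)$, and define $\Gamma_2(\alpha)$ through local primitives. Where $\alpha$ is closed and harmonic,
$$\Delta\Gamma(\alpha)=2\Gamma_2(\alpha)\ge0.$$

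Set
$$H_\alpha(x)^2=\sum_{y\in B(x,L)}\Gamma_2(\alpha)(y).$$
Call $\alpha$ *parallel at $x$* if it is closed at $x$ and $H_\alpha(x)=0$. By Lemma 2, all the identities of Proposition 1 then hold in the rows indexed by $B(x,2)$.

Only finitely many quadratic forms $\alpha\mapsto H_\alpha(x)^2$ occur in $\mathcal G$. This gives:

> **(G)** If $\alpha$ is closed at $x$, then on $B(x,L+2)$ it is within $CH_\alpha(x)$ of a form parallel at $x$.

Let $\Sigma_\alpha(x)=\{0\}\cup\{\alpha(x,z):z\sim x\}$. For a parallel form this set is locally constant. So (G) gives, for $y\sim x$,
$$d_{\rm Haus}(\Sigma_\alpha(x),\Sigma_\alpha(y))+\big|\sqrt{\Gamma(\alpha)(x)}-\sqrt{\Gamma(\alpha)(y)}\big|\le CH_\alpha(x).\tag{4}$$
It also gives $|\Delta f|\le CH_{df}$. Hence, for some $N=N(\mathcal G)$,
$$(\Delta f)^2\le NP_1\Gamma_2(f).\tag{5}$$
A resolvent version of (5) for unweighted graphs underlies [GHH].

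Applying $P_1$ to (2) and using (5) yields $\|\Delta P_tf\|_\infty\le Ct^{-1/2}\|\nabla f\|_\infty$. With (3), this gives
$$\|\Delta P_tf\|_\infty\le C\|f\|_\infty/t.\tag{6}$$
It also provides *cutoffs*: functions $0\le\zeta\le1$, equal to $1$ on $B(x,r)$ and supported in $B(x,2r)$, with $r|\nabla\zeta|+r^2|\Delta\zeta|\le C$. Indeed, for $g=d(x,\cdot)$ we have $|P_{\epsilon r^2}g-g|\le C\sqrt\epsilon\,r$, so we may take a smooth function of $r^{-1}P_{\epsilon r^2}g$.

**Labels.** Let $W(B)$ be the space of forms parallel at every point of a ball $B$, restricted to the edges meeting $B$. The constant $\Gamma(\omega,\omega')$ is an inner product on $W(B)$. Restriction to a smaller ball is isometric.

Given $\omega^1,\dots,\omega^k\in W(B)$, label each oriented edge $e$ by $(\omega^i(e))_i\in\mathbb R^k$. We allow paths to have stationary steps, labelled $0$. Apply Proposition 1 and Lemma 2 to a linear combination of the $\omega^i$ that separates the labels. We obtain:

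> **(L)** The set $S$ of nonzero labels leaving a vertex of $B$, and their total rates $c_s=c_{-s}$, do not depend on the vertex. If a path $x,y,z$ with $x\in B$ has labels $(s,t)$, then some path $x,y',z$ has labels $(t,s)$.

Since $S=-S$ and $|S|\le D$, we have $\dim W(B)\le K$.

## 4. Almost parallel forms are close to parallel forms

**Theorem 3.** *Let $(G_n,x_n,R_n)$ be a blow-down sequence. Let $\alpha_n$ be uniformly bounded forms, closed and harmonic on $B(x_n,R_n)$. Suppose that $\operatorname{av}_{B(x_n,R_n)}|\Gamma(\alpha_n)-\gamma|\to0$ for a constant $\gamma$. Then, along a subsequence, there are $\omega_n\in W(B(x_n,R_n/100))$ with $\alpha_n-\omega_n\to0$ uniformly on the edges meeting that ball.*

*Proof.* We drop the index $n$. Constants may depend on the sequence, but not on $n$. Write $H=H_\alpha$ and $H_*(y)^2=\sum_{B(y,2L+3)}\Gamma_2(\alpha)$. Testing $\Delta(\Gamma(\alpha)-\gamma)=2\Gamma_2(\alpha)$ against a cutoff gives
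$$R^2\operatorname{av}_{B(x,R/4)}H_*^2\to0.\tag{7}$$

*Step 1: rounding.* By (4), (7) and (S), the function $y\mapsto\operatorname{dist}(t,\Sigma_\alpha(y))$ has mean oscillation $o(1)$ on $B(x,R/8)$, for each $t\in\mathbb R$. Using finite nets of values $t$, we see that the average of $d_{\rm Haus}(\Sigma_\alpha(y),\Sigma_\alpha(y'))$ over pairs in this ball tends to $0$.

These sets are bounded and have at most $D+1$ elements. So, along a subsequence, there is a fixed finite symmetric set $S_0\ni0$ such that
$$v(y):=\max_{z\sim y}\operatorname{dist}(\alpha(y,z),S_0)\to0\quad\text{in mean on }B(x,R/8).$$
Let $\omega(e)$ be the point of $S_0$ nearest to $\alpha(e)$, with ties broken towards $0$. Put
$$w(y)=H(y)+\max_{B(y,L+2)}v.$$
Then $|\nabla w|\le CH_*$ by (4), and $\operatorname{av}_{B(x,R/10)}w^2\to0$.

By (G), on $B(y,L+2)$ the form $\omega$ is within $Cw(y)$ of a form parallel at $y$. There are only finitely many $S_0$-valued forms on such balls. Hence there is $\eta>0$ such that $\omega$ is parallel at $y$ whenever $w(y)<\eta$.

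It remains to prove that $w\to0$ *uniformly* on $B(x,R/100)$.

Let $\chi\in[0,1]$ be a Lipschitz function of $w$, equal to $1$ where $w\le\eta/2$ and to $0$ where $w\ge\eta$. Define
$$Y=\chi\Gamma(\alpha-\omega)+(1-\chi)\Gamma(\alpha)=\Gamma(\alpha)-2\chi\Gamma(\alpha,\omega)+\chi\Gamma(\omega).$$
Since $0\in S_0$ and $\alpha$ is bounded, $cv^2\le Y\le Cw^2$.

*Step 2: a stress–energy identity.* We claim that, for $\varphi$ supported in $B(x,R/10)$,
$$2\sum m\varphi\,\Gamma_2(\alpha)-\sum mY\Delta\varphi\le C\sum m|\nabla\chi||\nabla\varphi|.\tag{8}$$
We treat the three terms of $Y$ in turn. First, $\sum m\Gamma(\alpha)\Delta\varphi=2\sum m\varphi\Gamma_2(\alpha)$. Next, $\Gamma(\omega)$ is locally constant near the support of $\chi$. So $|\nabla(\chi\Gamma(\omega))|\le C|\nabla\chi|$, and summation by parts handles the last term.

For the middle term, let $\Delta(y,z)$ denote the matrix of $\Delta$, diagonal included. Put
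$$\tau(a,y,b)=m(y)\Delta(y,a)\Delta(y,b)\big(\omega(y,a)+\omega(y,b)\big),$$
$$J=\sum_{a,y,b}\chi(y)\,\tau(a,y,b)\,(\varphi(b)-\varphi(a))\,\big(\alpha(a,y)+\alpha(y,b)\big).$$

Fix $y$ with $\chi(y)\ne0$, and write $\alpha=df$ near $y$. Since $\omega$ is harmonic at $y$, we have $\sum_a\tau=\sum_b\tau=0$. So only the cross terms of $(\varphi(b)-\varphi(a))(f(b)-f(a))$ contribute. As $\Delta f(y)=0$, this gives
$$J=-4\sum m\chi\,\Gamma(\alpha,\omega)\Delta\varphi.$$

Now fix $a,b$ instead. The last factor in $J$ does not depend on $y$, because $\alpha$ is closed. If $\chi(a)\neq0$, then
$$\sum_y\tau(a,y,b)=m(a)[A_0,A_1](a,b)=0,$$
where $A_1$ is formed from $\omega$. We may therefore replace $\chi(y)$ by $\chi(y)-\chi(a)$ in $J$. This gives $|J|\le C\sum m|\nabla\chi||\nabla\varphi|$ and proves (8).

*Step 3: descent through the scales.* Fix $y_0\in B(x,R/100)$, and write $B_\lambda=B(y_0,\lambda)$ and $V_\lambda=m(B_\lambda)$. All estimates below are uniform in $y_0$. Let $T$ be the largest power of $2$ below $R/1000$. The variables $r\le T$ and $\lambda$ range over $1,2,4,\dots$. Define
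$$e(\lambda)=\lambda^2\operatorname{av}_{B_{4\lambda}}H_*^2,\qquad \Phi(r)=\operatorname{av}_{B_{2r}}w^2+\sum_{r\le\lambda\le T}e(\lambda).$$

Let $\zeta$ be a cutoff for $B_{5T}$, and take $\varphi=\zeta\int_{r^2}^{4T^2}p_t(y_0,\cdot)\,dt$. With $L'=2L+3$, (K) and doubling give
$$\varphi\ge c\sum_{r\le\lambda\le T}\frac{\lambda^2}{V_\lambda}\mathbf 1_{B_{4\lambda+L'}},\qquad |\nabla\varphi|\le C\sum_{r\le\lambda\le16T}\frac{\lambda}{V_\lambda}\mathbf 1_{B_\lambda},$$
$$-\Delta\varphi\ge\frac{c}{V_r}\mathbf 1_{B_{4r+L'}}-\frac{C}{V_T}\mathbf 1_{B_{11T}}.$$
Insert these in (8). The average of $Y$ on $B_{11T}$ is $o(1)$. By (7), so are the terms with $\lambda>T$. Hence
$$\Phi(r)\le\epsilon_n+C\sum_{r\le\lambda\le T}\lambda\operatorname{av}_{B_\lambda}|\nabla\chi|,\tag{9}$$
where $\epsilon_n\to0$. We may assume $\Phi(T)\le\epsilon_n$.

Suppose $\operatorname{av}_{B_{2\lambda}}w^2\le(\eta/4)^2$. By (S), the set $\{w>\eta/2\}$ occupies a fraction at most $Ce(\lambda)^{p/2}$ of $B_{2\lambda}$. The function $|\nabla\chi|\le CH_*$ vanishes at distance more than $1$ from this set. Cauchy–Schwarz then gives
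$$\lambda\operatorname{av}_{B_\lambda}|\nabla\chi|\le Ce(\lambda)^{1+\beta},\qquad\beta=(p-2)/4>0.\tag{10}$$

We show $\Phi(r)\le2\epsilon_n$ by downward induction on $r$. Suppose it holds at all scales from $2r$ to $T$. Doubling gives $\Phi(r)\le C\Phi(2r)\le C'\epsilon_n$. For large $n$, (10) therefore applies to every term in (9), and
$$\Phi(r)\le\epsilon_n+C(C'\epsilon_n)^{1+\beta}\le2\epsilon_n.$$
At $r=1$ we obtain $w(y_0)^2\le C\epsilon_n$. ∎

## 5. Limits are RCD spaces

**Proposition 4.** *Every limit $(X,\rho,\mu)$ of a blow-down sequence is $RCD(0,N)$. The heat kernels of the rescaled generators $R_n^2\Delta$ converge locally uniformly to the heat kernel of $X$.*

*Proof.* We work in rescaled units. By (K) and (6), the kernels are locally equicontinuous for $t>0$ and have uniform exponential tails. A subsequential limit is the kernel of a conservative symmetric Feller semigroup, with the upper bound in (K) for all $t>0$. Its Dirichlet form
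$$\mathcal E(f)=\lim_{t\to0}\frac1{2t}\iint(f(y)-f(z))^2p_t(y,z)\,d\mu\,d\mu$$
is regular. The tail bound shows that $\mathcal E$ is strongly local. It also shows that compactly supported Lipschitz functions lie in the domain, with $\Gamma(f)\le C\operatorname{Lip}(f)^2$.

On $G_n$, (2) and (5) give
$$P_{R_n^{-2}}\,a''\ge\tfrac4NP_s\big((\Delta P_{t-s}f)^2\big).$$
Take $f\in C_c(X)$ and approximate it by functions on $G_n$. The functions $a$ converge locally uniformly for $0<s<t$. So do the functions $\Delta P_{t-s}f$, because (6) bounds the second time derivatives. Thus $BE(0,N)$ holds on $X$ for $f\in C_c$, and by density for $f\in L^2$.

Let $f$ be a bounded function in the domain with $\Gamma(f)\le1$. Then $P_t(f^2)-(P_tf)^2\le2t$. Approximate $f$ in $L^2$ by uniformly bounded functions $f_n$ on $G_n$. By (3),
$$\Gamma(P_tf_n)\le1+o(1)\quad\text{uniformly on bounded sets.}\tag{11}$$
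So $P_tf$ is $C$-Lipschitz for every $t$, and hence so is $f$. It follows that $d_{\mathcal E}\asymp\rho$, and (R1) applies.

It remains to show $d_{\mathcal E}=\rho$. For $f=(r-d_{\mathcal E}(y,\cdot))_+$ we can take $f_n$ with uniformly bounded supports. By (K), the estimate (11) then holds on all of $G_n$. So $f$ is $1$-Lipschitz for $\rho$, and $d_{\mathcal E}\le\rho$.

Conversely, $\rho(y,z)=f(y)-f(z)$ for a limit $f$ of uniformly bounded functions with $\Gamma(f_n)\le1$. By (3) on $G_n$, we have $P_t(f^2)-(P_tf)^2\le2t$. By (3) on $X$, the function $P_tf$ is $1$-Lipschitz for $d_{\mathcal E}$. Letting $t\to0$ gives $\rho\le d_{\mathcal E}$.

The limit kernel is thus determined by $X$, so no subsequence was needed. ∎

**Remark.** Finiteness of $Q$ entered this proof only through (5), which can be replaced by $CD(0,N)$ itself. So scaling limits of *any* $CD(0,N)$ chain as in [PR] are $RCD(0,N)$. Bishop–Gromov then gives the doubling theorem of [PR] with the Euclidean constant at large scales:
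$$\limsup_{r\to\infty}\ \sup_x\ \frac{m(B^\rho(x,2r))}{m(B^\rho(x,r))}\le2^N.$$

## 6. Exact coordinates

In this section constants may depend on the sequence.

**Lemma 5.** *Suppose a blow-down sequence converges to $\mathbb R^k\times Y$ with $k\ge1$. Let $\xi^1,\dots,\xi^k$ be the Euclidean coordinates centred at the base point, and let $B_n=B(x_n,R_n)$. Along a subsequence there are functions $f_n^i$ and forms $\omega_n^i\in W(B_n)$ such that, uniformly on $B_n$,*
$$f_n^i/R_n\to\xi^i,\qquad\omega_n^i-df_n^i\to0.$$
*The Gram matrices of $(\omega^i_n)_i$ and their inverses are bounded.*

*Proof.* Fix $\xi=\xi^i$. In rescaled units, choose uniformly Lipschitz $g_n\to\xi$. The convex functions $a_n(s)=P_s((P_{2-s}g_n)^2)(x_n)$ converge to $2s$. So $a_n''(s_n)\to0$ for some $s_n\in[1,3/2]$.

Put $u_n=R_nP_{2-s_n}g_n$ and return to the original units. The $u_n$ are uniformly Lipschitz, and $u_n/R_n\to\xi$. By (2) and (K), $R_nH_{du_n}\to0$ in mean square on $B(x_n,AR_n)$, for every fixed $A$. Hence $R_n\Delta u_n\to0$ in mean square. By (4) and (S), $\Gamma(u_n)$ tends in mean to a constant along a subsequence.

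Let $f_n$ be harmonic on $B'=B(x_n,1000R_n)$ and equal to $u_n$ outside. The maximum principle gives $|f_n-u_n|\le CR_n$. Therefore
$$\sum m\,\Gamma(f_n-u_n)=\sum_{B'}m\,(f_n-u_n)\Delta u_n=o(m(B')).$$
So $\Gamma(f_n)$ also tends in mean to a constant. By (H) it is bounded on $B(x_n,400R_n)$. By (S) and the Lipschitz bound, after subtracting constants we have $f_n-u_n=o(R_n)$ uniformly on $B_n$. Now apply Theorem 3 to $df_n$.

If a unit combination of the $\omega_n^i$ tended to $0$, the same combination of the $\xi^i$ would be constant near the base point. This bounds the inverse Gram matrices. ∎

A *frame of rank $k$* on a ball $B$ is a map $F=(F^1,\dots,F^k)$ such that the $dF^i$ are orthonormal elements of $W(B)$. The forms of Lemma 5 need not be exact, since $B_n$ may contain long noncontractible loops that collapse in the limit. We now correct this.

**Proposition 6.** *If a blow-down sequence converges to $\mathbb R^k$, then for some $\delta>0$ and infinitely many $n$ the ball $B(x_n,\delta R_n)$ carries a frame of rank $k$.*

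*Proof.* We may assume $k\ge1$. Write $B_n(\delta)=B(x_n,\delta R_n)$. The dimension of $W(B_n(\delta))$ is bounded and monotone in $\delta$. After passing to a subsequence and multiplying $R_n$ by a small constant, we may therefore assume that, for each $\delta\in(0,1]$,
$$W(B_n(\delta))=W(B_n(1))=:W_n\quad\text{for large }n.\tag{12}$$
Take $f_n=(f_n^i)_i$ and $\omega_n^i$ from Lemma 5. For $\omega\in W_n$ define
$$\|\omega\|_\delta=\min_g\ \max_{e\subset B_n(\delta)}|\omega(e)-dg(e)|=\sup_\gamma\frac{|\omega(\gamma)|}{|\gamma|}.$$
Here $\gamma$ runs over closed paths in $B_n(\delta)$, and $\omega(\gamma)$ is the sum of $\omega$ along $\gamma$. To check the equality, let $b$ be the supremum, and let $g(y)$ be the infimum of $\omega(\gamma)+b|\gamma|$ over paths from $x_n$ to $y$ in the ball.

*Claim 1. There are $\delta_1>0$ and $C$ such that, for every $\delta>0$ and all large $n$, we have $\|\cdot\|_{\delta_1}\le C\|\cdot\|_\delta$ on $W_n$.*

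Label the edges using a basis of $W_n$. For a label $s$, let $\pi(s)\in\mathbb R^k$ list the corresponding values of the $\omega_n^i$. By the bound on the Gram matrices, there are labels $s_1,\dots,s_k$ for which the matrix $(\pi(s_i))_i$ and its inverse are bounded.

For $y\in B_n(\delta_1)$, let $\nu(y)\in\mathbb Z^k$ consist of the integer parts of the coordinates of $-f_n(y)$ in the basis $(\pi(s_i))_i$. A *return path* from $y$ is a path that makes $|\nu_i(y)|$ steps with label $\operatorname{sgn}(\nu_i(y))s_i$ for each $i$, in any order.

For small $\delta_1$, return paths exist by (L) and stay in $B_n(1/2)$. Since $\omega_n^i-df_n^i\to0$, the endpoint $a$ of a return path satisfies $f_n(a)=o(R_n)$. Since $f_n/R_n$ converges to the identity of $\mathbb R^k$, it follows that $d(a,x_n)=o(R_n)$.

Let $y'\sim y$, and take a return path from $y$ to $a$. Prefix it with the edge from $y'$ to $y$. Since $|\nu(y)-\nu(y')|\le C$, at most $C$ of its steps are not needed in a return path from $y'$. Use (L) to move these steps to the end. Then complete the remaining initial part to a return path from $y'$, ending at some $a'$.

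This joins $a$ to $a'$ by a path of length at most $C$. Its labels sum to
$$\operatorname{label}(y,y')+\sum_i(\nu_i(y')-\nu_i(y))s_i.$$

Repeat the construction while going $l$ times around a closed path $\gamma\subset B_n(\delta_1)$. The $\nu$-terms telescope. We obtain a path in $B_n(\delta)$, not necessarily closed, of length at most $Cl|\gamma|$, along which $\omega$ sums to $l\omega(\gamma)$. If $g$ realizes $\|\omega\|_\delta$, then
$$l\,|\omega(\gamma)|\le Cl|\gamma|\,\|\omega\|_\delta+\operatorname{osc}_{B_n(\delta)}g.$$
Letting $l\to\infty$ proves Claim 1.

Let $E_n\subset W_n$ be the kernel of $\|\cdot\|_{\delta_1}$.

*Claim 2. There is $c>0$ such that $\|\omega\|_{\delta_1}\ge c\operatorname{dist}(\omega,E_n)$ on $W_n$ for large $n$.*

Suppose not. Choose $\omega_n$ minimizing $\|\omega_n\|_{\delta_1}=:\epsilon_n>0$ subject to $\operatorname{dist}(\omega_n,E_n)=1$. Along a subsequence, $\epsilon_n\to0$.

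Let $g_n$ minimize $\sum mq\,(\omega_n-dg)^2$ over the edges of $B_n(\delta_1)$, and put $\alpha_n=(\omega_n-dg_n)/\epsilon_n$. This form is closed, harmonic in the interior of the ball, and bounded in mean square. By (H), the subharmonic function $\Gamma(\alpha_n)$ is bounded on $B_n(\delta_1/4)$.

Along a subsequence, $M(\delta)=\lim_n\max_{B_n(\delta)}\Gamma(\alpha_n)$ exists for all small dyadic $\delta$. It decreases to some $M_0$ as $\delta\to0$. Apply the last part of (H) to $\max_{B_n(4\delta)}\Gamma(\alpha_n)-\Gamma(\alpha_n)$. This gives
$$\lim_{\delta\to0}\limsup_n\ \operatorname{av}_{B_n(\delta)}|\Gamma(\alpha_n)-M_0|=0.$$

Choose $\sigma_n\to0$ so slowly that Theorem 3 applies on $B_n(100\sigma_n)$, and that (12) and Claim 1 hold with $\delta=\sigma_n$. We obtain bounded $\omega_n'\in W_n$ with $\alpha_n-\omega_n'\to0$ uniformly on $B_n(\sigma_n)$. Hence
$$\|\omega_n-\epsilon_n\omega_n'\|_{\delta_1}\le C\|\omega_n-\epsilon_n\omega'_n\|_{\sigma_n}=o(\epsilon_n).$$
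But $\operatorname{dist}(\omega_n-\epsilon_n\omega_n',E_n)\to1$. This contradicts the minimality of $\epsilon_n$ and proves Claim 2.

Since $\|\omega_n^i\|_{\delta_1}\to0$, Claim 2 shows that each $\omega_n^i$ is within $o(1)$ of $E_n$. So $\dim E_n\ge k$ for large $n$. Primitives of $k$ orthonormal elements of $E_n$ form a frame on $B_n(\delta_1/2)$. ∎

**Corollary 7.** *Let $z$ be a $k$-regular point of a limit $X$, and let $z_n\to z$. For some $\delta>0$ and all large $n$, the ball $B(z_n,\delta R_n)$ carries a frame of rank $k$.*

*Proof.* Otherwise we can choose $n_i$ such that $B(z_{n_i},R_{n_i}/i^2)$ carries no such frame, while $(G_{n_i},z_{n_i},R_{n_i}/i)$ is a blow-down sequence converging to $\mathbb R^k$. This contradicts Proposition 6. ∎

## 7. Flatness and the conserved density

Fix a blow-down sequence with limit $X$. Passing to subsequences, we assume that $d/R_n$ also converges, and use its limit to define balls $B(y,r)\subset X$.

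Let $F_n$ be frames of rank $k$ on $B(y_n,r_n)$, where $y_n\to y$, $r_n/R_n\to r\in(0,\infty)$ and $F_n(y_n)=0$. Along a subsequence, $F_n/R_n$ converges to a Lipschitz map $F$.

**(F1)** *On the interior of $B(y,r/3)$, the map $F$ is open, and its components are harmonic with orthonormal gradients.*

The labels of $F_n$ satisfy $\sum_sc_s\,s\otimes s=2I$. By (L), we can change $F_n$ by any vector $\xi$, up to an error $O(1)$, along a path of length $O(|\xi|)$. So $F$ is open.

Next, $\Delta F_n^i=0$ and $\Delta(F_n^iF_n^j)=2\delta_{ij}$. After rescaling and multiplying by a cutoff, these functions have bounded Laplacians. Passing to the limit in $P_tu-u=\int_0^tP_s\Delta u\,ds$ gives the same two identities for $F$.

**(F2)** *There is $c_1=c_1(\mathcal G)>0$ such that, if $y$ is in the closure of the $k$-regular points, then $F$ is a $\rho$-isometric embedding on $B(y,2c_1r)$.*

Apply (R3) on a ball of radius comparable to $r$, centred at a $k$-regular point $z$ very close to $y$. A geodesic $\gamma$ from $z$ maps to a geodesic of $\mathbb R^k\times Z$. So the ratio $|F(\gamma_t)-F(z)|/\rho(\gamma_t,z)$ is constant in $t$.

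By (F1), applied to a diagonal sequence, any blow-up of $F$ at $z$ is a linear isometry of $\mathbb R^k$. The ratio is therefore $1$. Hence the $Z$-component is constant.

Let $F'$ be a frame on a graph ball $B(y',r')$ whose labels generate a lattice $\Lambda$. Define its *density* by
$$\theta(F')=\frac{m\{a\in B(y',c_1r'):F'(a)=F'(y')\}}{\operatorname{covol}\Lambda}.$$
In rank $0$ the covolume is taken to be $1$.

**(F3)** *In the situation of (F2), $\theta(F_n)$ is defined for large $n$. On the interior of $B(y,c_1r)$ we have $\mu=c\mathcal H^k$, where*
$$c=\lim_n\ \theta(F_n)R_n^k/V(x_n,R_n).$$

By (F2), the fibres of $F_n$ in $B(y_n,\frac32c_1r_n)$ have diameter $o(R_n)$. Write $[a]$ for the fibre through $a$. Suppose $a\sim a'$ in $B(y_n,c_1r_n)$, with label $s\ne0$. The $s$-edges leaving $[a]$ are exactly the reverses of the $(-s)$-edges leaving $[a']$. Reversibility gives $c_sm([a])=c_{-s}m([a'])$. So all these fibres have the same mass.

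Let $\Lambda_n$ be the group generated by the labels. Take $\xi=\sum_sn_ss\in\Lambda_n$ with $|\xi|\le\epsilon R_n$, where $\epsilon$ is small and fixed. Starting from $a$, take steps following $\sum_s\lfloor tn_s\rfloor s$ for $0\le t\le1$. The image of this path under $F_n$ stays within $O(1)$ of a segment. By (F2) the path stays near $a$, and so it reaches the value $F_n(a)+\xi$.

Balls are finite, so $\Lambda_n$ is discrete. It is a lattice with covering radius $O(1)$. Locally, $F_n$ pushes $m$ forward to the fibre mass times counting measure on $\Lambda_n$. Letting $n\to\infty$ proves (F3).

### Proof of Theorem B

Assume $X$ is not a point. By Corollary 7, (F2) and (F3), each $k$-regular point has a neighbourhood isometric to an open subset of $\mathbb R^k$, on which $\mu$ is a multiple of $\mathcal H^k$. Moreover $k\le K$.

Consider a geodesic starting at a $k$-regular point. The set of interior times at which it is $k$-regular is nonempty and open. By (R4) it is also closed, as in [CN]. So the whole interior is $k$-regular. It follows that only one $k$ occurs, that the regular set is convex, and that $\mu=c\mathcal H^k$ on it with a single constant $c$. The regular set has full measure by (R4).

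On this flat set, $|\mathrm{Hess}f|^2\ge(\Delta f)^2/k$. So (R2) gives $BE(0,k)$, and $X$ is $RCD(0,k)$. Thus
$$s\mapsto\mu(B^\rho(z,s))/s^k\quad\text{is nonincreasing and bounded.}\tag{13}$$
The bound is $c$ times the volume of the Euclidean unit ball. It holds at regular points, and hence everywhere by density. In particular $\mu$ is locally Ahlfors $k$-regular, so the singular set is also $\mathcal H^k$-null. ∎

We write $\dim X=k$, with $\dim X=0$ for a point.

**Proposition 8.** *Let $\dim X=k$. Consider two sequences of rank $k$ frames, on balls of radii comparable to $R_n$, centred within distance $O(R_n)$ of $x_n$. For large $n$ their densities are defined and exactly equal. Their common value $\theta_n$ satisfies $\theta_nR_n^k/V(x_n,R_n)\to c\in(0,\infty)$.*

*Proof.* It suffices to prove this along a subsequence of any given subsequence. By (F2) and (F3), the limits of the two centres are regular. Join them by a geodesic, which lies in the regular set. Cover it by finitely many of the inner balls $B(z,c_1\delta_z)$ supplied by Corollary 7. This reduces the claim to two frames $F_n,F_n'$ whose inner balls overlap in the limit.

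On a small ball in the overlap, each $dF_n'^{\,i}$ lies in the span of the $dF_n^j$ for large $n$. Otherwise we would have frames of rank $k+1$. By (F1), they would give a Lipschitz open map from an open subset of $\mathbb R^k$ to $\mathbb R^{k+1}$, which is impossible.

So $F_n'$ is the composition of $F_n$ with a Euclidean isometry on that ball. The two frames have congruent lattices and the same fibres near its centre. Hence their densities agree. The limit is given by (F3). ∎

## 8. Proof of Theorem A

*Step 1: dimension does not increase with scale.* Consider a blow-down sequence whose limit has dimension $j$, and let $0<\delta<1$. By (13) and $\rho\asymp d$, the limit points of
$$V(x_n,\delta sR_n)/V(x_n,sR_n)$$
are at least $\delta^j/C_1$ for every $s>0$. They are at most $C_1\delta^j$ for all small $s$. Here $C_1$ depends only on $\mathcal G$.

Fix $\delta$ with $C_1\sqrt\delta<1$. Call $(y,R)$ *$k$-thick* if $V(y,\delta R)\le\delta^{k-1/2}V(y,R)$. Then:

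- (a) If all the $(x_n,R_n)$ are $k$-thick, then $\dim X\ge k$.
- (b) If $\dim X\ge k$, then for each small $s>0$ the pair $(x_n,sR_n)$ is $k$-thick for large $n$.

Consequently there is $M_0\geq2$ with the following property. If $(y,R)$ is $k$-thick and $R\ge M_0$, then $(y,R')$ is $k$-thick for some $R'\in[R/M_0,R/2]$. Indeed, counterexamples with $M_0=n$ would form a blow-down sequence violating (a) or (b).

For $1\le k\le K$ put
$$\ell_k(y)=\sup\big(\{1\}\cup\{R\ge1:(y,R)\text{ is $k$-thick}\}\big),$$
and set $\ell_0=\infty$ and $\ell_{K+1}=1$. These numbers are nonincreasing in $k$. By iterating the property above, every interval $[R/M_0,R]$ with $2M_0\le R\le\ell_k(y)$ contains a $k$-thick radius. With (a) and (b), this shows:
$$\text{if }R_n\le\ell_k(x_n)\text{ and }\ell_{k+1}(x_n)/R_n\to0,\text{ then every limit has dimension }k.\tag{14}$$

*Step 2: the formula at one vertex.* We obtain constants $M\ge M_1$ with the following properties.

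- (i) If $M_1\ell_{k+1}(y)\le R\le\ell_k(y)$, then some ball of radius $R/M_1$ centred in $B(y,R)$ carries a frame of rank $k$.
- (ii) Let $I_k(y)=[M\ell_{k+1}(y),\ell_k(y)]\cap\mathbb R$, and let $R\in I_k(y)$. Then all rank $k$ frames with centre in $B(y,3R)$ and radius in $[R/M_1,2R/M_1]$ have the same density $\theta_k(y,R)$. Moreover, $M^{-1}\le V(y,R)/(\theta_k(y,R)R^k)\le M$.

For (i), counterexamples with $M_1=n$ would contradict (14) and Corollary 7. With $M_1$ fixed, counterexamples to (ii) with $M=n$ would contradict (14) and Proposition 8.

By (i) and (ii), $\theta_k(y,R)=\theta_k(y,R')$ whenever $R\le R'\le2R$ both lie in $I_k(y)$. So $\theta_k(y,R)=\theta_k(y)$ is independent of $R$. For the same reason,
$$\theta_k(y)=\theta_k(y')\quad\text{if }y\sim y'\text{ and }I_k(y)\cap I_k(y')\ne\emptyset.\tag{15}$$

By (ii) and doubling, $V(y,R)/R^k$ varies by a bounded factor on $[\ell_{k+1}(y),\ell_k(y)]$. Since $V(y,1)\asymp m(y)$, we get
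$$V(y,R)\asymp m(y)\prod_{i=1}^K\min(R,\ell_i(y)),\qquad R\ge1.\tag{16}$$

*Step 3: independence of the vertex.* Put $a_k(y)=\log\big(m(y)\prod_{i>k}\ell_i(y)\big)$. By (16),
$$e^{a_k(y)}\asymp\sup_{R\ge1}V(y,R)/R^k.$$
So the least index $k_0$ with $a_{k_0}(y)<\infty$ is independent of $y$. For $k\ge k_0$, the function $a_k$ changes by $O(1)$ across an edge. Hence $\ell_i(y)\asymp\ell_i(y')$ for neighbours $y,y'$.

For $k_0\le k\le K$, let $b_k(y)=\log\theta_k(y)$ if $I_k(y)\ne\emptyset$, and $b_k(y)=a_k(y)$ otherwise. Put $b_{K+1}=b_K$. Then $b_k=a_k+O(1)$. For $k_0<k\le K$,
$$D_k:=b_{k-1}-2b_k+b_{k+1}=\log(\ell_k/\ell_{k+1})+O(1).$$
Together with (15), this gives a constant $C_2>0$ such that, for $y\sim y'$:

- $D_k(y)\ge-C_2$ and $|b_k(y)-b_k(y')|\le C_2$;
- $b_k(y')=b_k(y)$ if $k=k_0$ or $D_k(y)>C_2$.

We finish with a maximum principle in the index $k$. Let $h_k=3C_2(1+k(2K+1-k))$. Its second differences equal $-6C_2$, and $h_{K+1}=h_K$. Fix $x$. We claim that
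$$b_k(y)>b_k(x)-h_k\qquad\text{for all $y$ and }k_0\le k\le K.$$
This holds at $y=x$. Suppose it holds at $y$ but fails at a neighbour $y'$ for some $k$. Then $b_k(y')\neq b_k(y)$, so $k>k_0$ and $D_k(y)\le C_2$. On the other hand, $b_k(y)\le b_k(x)-h_k+C_2$. Using the claim at $y$ for the indices $k\pm1$, we get
$$D_k(y)\ge D_k(x)+6C_2-2C_2\ge3C_2,$$
a contradiction. The claim follows by connectedness.

Exchanging $x$ and $y$ gives $a_k(y)=a_k(x)+O(1)$ for all $x,y$. Thus $m(y)\asymp m(x)$ and $\ell_i(y)\asymp\ell_i(x)$. Now (16) proves the theorem. ∎

## 9. Proof of Theorem C

**1.** Proposition 1 gives one implication. Conversely, let $f$ be Lipschitz and harmonic. Then $\Gamma(f)$ is bounded and subharmonic. By (H), it tends to its supremum in mean on $B(o,R)$ as $R\to\infty$. By Theorem 3, $df$ is a pointwise limit of forms parallel on larger and larger balls. Hence $\Gamma_2(f)\equiv0$. The bound $j\le K$ follows from $\dim W(B)\le K$.

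**2.** By Proposition 1, $F$ has finitely many increments. Apply that proposition to a linear combination of the $f_i$ that separates them. This gives the statements about $T_s$ and $c_s$.

For any homomorphism $\phi:\Lambda\to\mathbb R$, the function $\phi(F-F(o))$ is Lipschitz. It is harmonic because $c_s=c_{-s}$. So $\Lambda$ has rank at most $j$. Since it spans $\mathbb R^j$, it is a lattice.

**3.** Normalize $F$ to be a frame. By (F1) and (R2), every tangent cone at infinity splits off $\mathbb R^j$.

Conversely, suppose one of them splits off $\mathbb R^i$. Lemma 5 gives $i$ uniformly independent parallel forms on $B(o,R_n)$, each within $o(1)$ of an exact form. Their subsequential pointwise limits are independent and parallel on $G$. They sum to zero on every closed path, so they are exact. Hence $i\le j$.

An asymptotic line gives a tangent cone at infinity $X$ in which $o$ is the midpoint of a geodesic. Any tangent cone of $X$ at $o$ then contains a line, so it splits by (R2). By a diagonal argument it is also a tangent cone at infinity of $G$. Hence $j\ge1$.

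**4.** Suppose that removing a finite set leaves $e\ge2$ infinite components, and let $X$ be a tangent cone at infinity. Since $\rho\asymp d$, the limits of these components divide $X\setminus\{o\}$ into $e$ disjoint unbounded open sets. Geodesics between different sets pass through $o$. So $X$ contains a line, and $X=\mathbb R\times Y$.

Since one point disconnects $X$, the space $Y$ is a point. Thus $e=2$, and $j=1$ by part 3. By Theorem A, $G$ has linear growth. ∎

## Appendix: the Poincaré inequality in the setting of [PR]

We follow the localisation idea of [GHH]. Under $CD(0,N)$, (2) gives $|P_tg-g|\le C\sqrt t$ for $1$-Lipschitz $g$. So the walk satisfies $\mathbb E_yd(y,X_t)\le C\sqrt t$. By the strong Markov property, it leaves $B(y,R)$ before time $t$ with probability at most $C\sqrt t/R$. By (3), the time-$t$ laws from $y$ and $y'$ differ by at most $Cd(y,y')/\sqrt t$ in total variation.

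Take $t=Ar^2$ and $B'=B(x,A^2r)$, with $A$ large. Let $\Pi$ be the time-$t$ transition matrix of the chain with jumps out of $B'$ suppressed. For $y,y'\in B(x,r)$ we then have
$$\sum_z\min(\Pi(y,z),\Pi(y',z))\ge\tfrac12.$$
Put $e(y)=\sum_z\Pi(y,z)(f(y)-f(z))^2$. The overlap bound gives $(f(y)-f(y'))^2\le4e(y)+4e(y')$. The spectral theorem gives $\sum_{B'}me\le2t\sum_{B'}m\Gamma(f)$. Averaging over $y,y'$ and using the doubling theorem of [PR] proves (1).
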